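\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HT}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Op}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\w}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
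\numberwithin{equation}{section}

\title[Sharp regularity for rough wave equations]{Sharp $L^p$ and $\HT^p_{FIO}$ regularity for rough wave equations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the fixed-time estimates of Seeger, Sogge and Stein for divergence-form wave equations with time-independent $C^{1,1}$ coefficients, in every dimension $n\geq 2$ and for all $1\le p\le\infty$. Below $C^{1,1}$ they fail: we construct coefficients that lie in $C^r$ for all $r<2$ and lose $n|\frac12-\frac1p|$ derivatives. For $C^r$ coefficients with $r\ge2$, we also prove well-posedness on the Hardy spaces for Fourier integral operators when $\frac{n-1}2|\frac12-\frac1p|<r-1$. This doubles the known range of $|\frac12-\frac1p|$. That range, and the Sobolev intervals in both results, are optimal up to endpoints.
\end{abstract}

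\maketitle
\tableofcontents

\section{Introduction}

This article determines how many derivatives the coefficients of a wave equation need for the sharp fixed-time $L^p$ estimates to hold.

Peral \cite{Pe} and Miyachi \cite{Mi} found that the flat wave equation loses $2s(p)$ derivatives on $L^p(\Rn)$, where
\[
s(p):=\frac{n-1}{2}\Big|\frac12-\frac1p\Big|.
\]
Seeger, Sogge and Stein \cite{SSS} obtained the same loss for smooth coefficients, and Hassell and Rozendaal \cite{HR} for a general class of rough ones. To reach all $p$, the latter result needs about $(n+1)/2$ derivatives of the coefficients. We show that two derivatives suffice in every dimension, and that fewer do not.

\subsection{Setting}

Let $a=(a_{ij}(x))$ be a real, symmetric, bounded and uniformly elliptic matrix on $\Rn$, $n\ge2$, and let $L=-\dv(a\nabla)$. We consider
\begin{equation}\label{eq:wave}
\partial_t^2u+Lu=F,\qquad u(0)=u_0,\qquad \partial_tu(0)=u_1 .
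\end{equation}
For $F=0$ one has $(u(t),\partial_tu(t))=S(t)(u_0,u_1)$, where
\[
S(t)=\begin{pmatrix}U_0(t)&U_1(t)\\U_{-1}(t)&U_0(t)\end{pmatrix}
:=\begin{pmatrix}\cos(t\sqrt L)&\sin(t\sqrt L)/\sqrt L\\-\sqrt L\sin(t\sqrt L)&\cos(t\sqrt L)\end{pmatrix}.
\]
As in \cite{HR}, $C^r_-$ denotes $C^r(\Rn)$ for noninteger $r$ and $C^{r-1,1}(\Rn)$ for integer $r$, with global bounds. We write $\HT^{s,p}=W^{s,p}(\Rn)$ for $1<p<\infty$. For $p=1$ and $p=\infty$, $\HT^{s,p}$ is the Sobolev space over the local Hardy space and over $\mathrm{bmo}$, respectively.

\subsection{Hardy spaces for Fourier integral operators}

The spaces $\HT^{s,p}_{FIO}$ are due to Smith \cite{Sa} for $p=1$, and to Hassell, Portal and Rozendaal \cite{HPR} in general. They are preserved by smooth wave propagators, and
\begin{equation}\label{eq:emb}
\HT^{s+s(p),p}\subseteq\HT^{s,p}_{FIO}\subseteq\HT^{s-s(p),p}.
\end{equation}
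Put $\bH^{s,p}:=\HT^{s,p}\times\HT^{s-1,p}$ and $\bH^{s,p}_{FIO}:=\HT^{s,p}_{FIO}\times\HT^{s-1,p}_{FIO}$.

For $a\in C^r_-$ with $r\ge2$, the main theorem of \cite{HR} gives well-posedness of \eqref{eq:wave} in $\bH^{s,p}_{FIO}$ if $1<p<\infty$,
\begin{equation}\label{eq:old}
2s(p)<r-1\quad\text{and}\quad 1-r+s(p)<s<r-s(p).
\end{equation}
The endpoints in $s$ are included for integer $r$, and the $L^p$ estimates follow from \eqref{eq:emb}. The condition on $p$ comes from Rozendaal's bounds for rough pseudodifferential operators \cite{Ro}. Liu, Rozendaal and Song \cite{LRS} added $p=1$, $p=\infty$ and lower order terms, again under \eqref{eq:old}. The same condition on $p$ appears in the recent local smoothing estimates of Rozendaal and Schippa \cite{RS}. Frey and Portal \cite{FP} treat all $1<p<\infty$ for Lipschitz coefficients with a product structure.

\subsection{Main results}

In the next two theorems all bounds are locally uniform in $t$. The operators are extended from Schwartz data for $p<\infty$, and defined by duality for $p=\infty$. Our first result has no restriction on $p$ or $n$.

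\begin{theorem}\label{thm:Lp}
Let $a\in C^r_-$ with $r\ge2$, and let $-r<s<r+1$. Then
\begin{equation}\label{eq:Lp}
\begin{aligned}
S(t)&:\bH^{s+2s(p),p}\to\bH^{s,p}&&(1\le p\le2),\\
S(t)&:\bH^{s,p}\to\bH^{s-2s(p),p}&&(2\le p\le\infty)
\end{aligned}
\end{equation}
boundedly. Moreover, $(1+L)^{-s(p)}\cos(t\sqrt L)$ is bounded on $L^p(\Rn)$ for all $1<p<\infty$.
\end{theorem}

For the second result, set $s_0:=\max(s(p)-r,\,3s(p)-2r)$ and
\[
J_p:=(s_0,r+1)\ \text{ for }p\le2,\qquad J_p:=(-r,1-s_0)\ \text{ for }p\ge2 .
\]

\begin{theorem}\label{thm:FIO}
Let $a\in C^r_-$ with $r\ge2$, and let $p\in[1,\infty]$ satisfy
\[
s(p)<r-1.
\]
Then $S(t)$ is bounded on $\bH^{s,p}_{FIO}$ for all $s\in J_p$. If $p<\infty$ and $s,s-1\in J_p$, then for all $(u_0,u_1)\in\bH^{s,p}_{FIO}$ and $F\in L^1_{\rm loc}(\R;\HT^{s-1,p}_{FIO})$ the problem \eqref{eq:wave} has a unique solution
\[
u\in C(\R;\HT^{s,p}_{FIO})\cap C^1(\R;\HT^{s-1,p}_{FIO})\cap W^{2,1}_{\rm loc}(\R;\HT^{s-2,p}_{FIO}).
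\]
\end{theorem}

For $C^{1,1}$ coefficients this covers all $1\le p\le\infty$ if $n\le4$, all $1<p<\infty$ if $n=5$, and $2\frac{n-1}{n+3}<p<2\frac{n-1}{n-5}$ if $n\ge6$. When $2s(p)<r-1$, the interval $J_p$ contains the closure of the interval in \eqref{eq:old}.

Apart from endpoints, none of the numerical conditions can be relaxed.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item There exists an $a\in\bigcap_{r<2}C^r_-$ such that $\cos\sqrt L$ is unbounded from $\HT^{\alpha,p}$ to $L^p(\Rn)$ whenever $1\le p<2$ and $\alpha<n(\frac1p-\frac12)$.
\item Let $r\ge2$, $p\in[1,\infty]$ and $s\in\R$. If $s(p)>r-1$ or $s\notin\overline{J_p}$, then $S(1)$ is unbounded on $\bH^{s,p}_{FIO}$ for some $a\in C^r_-$. If $s\notin[-r,r+1]$, then \eqref{eq:Lp} fails at $t=1$ for some $a\in C^r_-$.
\end{enumerate}
\end{theorem}

A loss of $n(\frac1p-\frac12)$ derivatives suffices even for measurable coefficients, by Sobolev embedding and finite propagation speed. So the optimal loss jumps from $n|\frac12-\frac1p|$ to $(n-1)|\frac12-\frac1p|$ at $C^{1,1}$. For spectral cluster and Strichartz estimates, in contrast, the loss in the examples of \cite{SS,ST02} is continuous in $r$. Part (2) shows that for $n\ge6$ the $L^p$ estimates hold in a range where $\HT^{s,p}_{FIO}$ need not be invariant for any $s$.

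We do not decide the case $s(p)=r-1$ or the endpoints of the Sobolev intervals. Lower order terms and operators in standard form are not considered.

\subsection{Overview of the proof}

Our framework is that of Smith \cite{Sb} and of \cite{HR}. At frequency $\la$ we truncate the coefficients to frequencies below $\la^{1/2}$, move wave packets along the geodesic flow, and measure them in tent spaces. The part of $a$ at frequency $M\la^{1/2}$ produces an error of size $M^{2-2r}$ on $L^2$, and it displaces a packet by $M$ units in phase space.

For Theorem \ref{thm:Lp} we follow the wave issuing from a small ball, in an $L^2$ space weighted by the distance to the wave front raised to a power $\gamma$. The error is bounded on this space if $\gamma<2$. Since the front is a hypersurface, the space controls the $L^1$ norm if $\gamma>1$. Neither condition involves $n$.

For Theorem \ref{thm:FIO} we average the error in time before estimating it. Packets with different directions separate, and we quantify this by an energy flux estimate. Its proof uses Alinhac's ghost weight \cite{Al}; characteristic energy estimates were combined with wave packets in \cite{ST05}. The averaged error has size about $M^{2-2r+2s(p)}$, and Young's method of integration \cite{Yo} replaces the usual iteration.

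Theorem \ref{thm:sharp}(1) uses layers of small diverging lenses. They stretch the wave front until it almost fills a set of unit volume.

\subsection{Organization of this article}

Section \ref{sec:tent} sets up tent spaces and wave packets. Section \ref{sec:flow} lifts the equation to phase space and contains the flux estimate. Section \ref{sec:rough} treats the rough part of the coefficients. Theorems \ref{thm:FIO}, \ref{thm:Lp} and \ref{thm:sharp} are proved in Sections \ref{sec:FIO}, \ref{sec:Lp} and \ref{sec:counter}, respectively.

\subsection{Notation}

Fix a radial $\psi_0\in C_c^\infty(\Rn)$ which equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Put $\psi_k=\psi_0(2^{-k}\cdot)-\psi_0(2^{1-k}\cdot)$ for $k\ge1$. We also view the $\psi_k$ as even functions on $\R$. We write $D=-i\nabla$, $H^s=W^{s,2}(\Rn)$, $a_l=\psi_l(D)a$ and $a^k=\sum_{l\le k/2}a_l$. Estimates with a decay exponent $N$ hold for every $N$.

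\section{Tent spaces and wave packets}\label{sec:tent}

Here we recall the theory of \cite{HPR}, with a dyadic frequency parameter, and choose our wave packets.

\subsection{Tent spaces}

Points of $Z=\Rn\times S^{n-1}$ are written $z=(y,\w)$ and $z'=(y',\w')$, and $|z-z'|$ is their Euclidean distance. By \cite[Section 2.1]{HPR}, $Z$ carries a doubling metric $d$ with
\[
d(z,z')^2\eqsim|z-z'|^2+|\w\cdot(y-y')| .
\]
Balls of radius $\varrho\le1$ have volume $\eqsim\varrho^{2n}$. For $1\le p\le2$, let $T^p_\sigma$ be the space of sequences $F=(F_k)_{k\ge0}$ of functions on $Z$ with finite norm
\[
\|F\|_{T^p_\sigma}=\Big\|\Big(\sum_k4^{k\sigma}\fint_{B(z,2^{-k/2})}|F_k|^2\Big)^{1/2}\Big\|_{L^p_z(Z)} .
\]
We call $k$ the level, and put $T^p=T^p_0$. Step functions in the scale parameter identify $T^p$ with a complemented subspace of the tent space in \cite{HPR}. Hence \cite[Section 2.2 and Theorem 3.7]{HPR} and \cite[Lemma 2.3]{HR} give the following facts.
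\begin{itemize}
\item $T^2=L^2(\Z_+\times Z)$, and the $T^p$ form a complex interpolation scale. Multiplying the radii $2^{-k/2}$ by a constant gives an equivalent norm.
\item Each $F\in T^1$ is an $\ell^1$ combination of atoms. An atom on a ball $B$ of radius $\varrho$ is supported in $B$, at levels with $2^{-k/2}\lesssim\varrho$, and has $L^2$ norm at most $|B|^{-1/2}$.
\item Call an operator \emph{almost diagonal} if its kernel from level $k$ to level $j$ vanishes unless $|j-k|\lesssim1$, and is $O(2^{kn}(1+2^{k/2}d(z,z'))^{-N})$. Such operators are bounded on $T^p_\sigma$.
\end{itemize}
By Cauchy--Schwarz, $\|F_k\|_{L^1}\le\|F\|_{T^1}$. If $F$ has the single level $j$ and support in $\Omega$, and $\Omega^*$ is the $2^{-j/2}$-neighborhood of $\Omega$, then
\begin{equation}\label{eq:CS}
\|F\|_{T^1}\le|\Omega^*|^{1/2}\|F\|_2 .
\end{equation}

\subsection{Wave packets}

Put $\rho_{\la,z}(x)=1+\la|\w\cdot(x-y)|+\la|x-y|^2$.

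\begin{definition}
A \emph{packet family} is a measurable family $e=(e_{k,z})$ of functions on $\Rn$ such that, with $\la=2^k$,
\[
|e_{k,z}|\lesssim\la^{\frac{3n+1}4}\rho_{\la,z}^{-N},\qquad
\supp\wh e_{k,z}\subseteq\{\xi:\lb\xi\rb\eqsim\la,\ |\xi-|\xi|\w|\lesssim\la^{1/2}\}.
\]
We write $\Op(\la^\gamma)$ for $\la^\gamma$ times a packet family, and $V_eF=\sum_k\int_ZF_k(z)e_{k,z}\ud z$.
\end{definition}

Packet families are preserved by the multipliers $m(D/\la)$, for $m$ in a bounded subset of $C_c^\infty$. They are also preserved under multiplication by functions that are bounded by a power of $\rho_{\la,z}$ and have frequencies $O(\la^{1/2})$. Polynomials in $\la\w\cdot(x-y)$ and $\la^{1/2}(x-y)$ are examples.

\begin{lemma}\label{lem:packets}
If $e$ and $e'$ are packet families, then $V_{e'}^*V_e$ is almost diagonal. The maps $V_e:T^p_\sigma\to\HT^{\sigma,p}_{FIO}$ and $V_e^*:\HT^{\sigma,p}_{FIO}\to T^p_\sigma$ are bounded.
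\end{lemma}

\begin{proof}
The product $\lb e_{k,z},e'_{j,z'}\rb$ vanishes unless $|j-k|\lesssim1$ and $|\w-\w'|\lesssim\la^{-1/2}$. In that case $1+\la d(z,z')^2\lesssim\rho_{\la,z}(x)\rho_{\la,z'}(x)$ for all $x$, which gives the first claim. The $\HT^{\sigma,p}_{FIO}$ norm is equivalent to a weighted tent space norm of $\mathcal Wf$, where $\mathcal W^*\mathcal W=I$ \cite[Proposition 3.4]{HR}. The transform $\mathcal W$ pairs $f$ with packets that have a continuous frequency parameter \cite[Lemma 4.1]{HPR}. So $\mathcal WV_e$ and $V_e^*\mathcal W^*$ obey the same kernel bounds, and are bounded.
\end{proof}

For a function $\Pi(X_0,X)$ on $\R\times\Rn$ with $\wh\Pi\in C_c^\infty([\frac18,8]\times B(0,\frac1{100}))$, the formula
\[
[\Pi]_{k,z}(x)=\la^{\frac{3n+1}4}\Pi\big(\la\w\cdot(x-y),\la^{1/2}(x-y)\big)
\]
defines a packet family. Fix such a $\Pi$, radial in $X$, with $\wh\Pi\ge0$ and $\wh\Pi>0$ on $[\frac14,4]\times\{0\}$. Put $\phi_{k,z}=[\Pi]_{k,z}$ for $k\ge1$, and $\wh\phi_{0,z}(\xi)=e^{-iy\cdot\xi}\psi_0(\xi/2)$. Write $V=V_\phi$, and $V_k$ for its restriction to level $k$.

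The operator $V_kV_k^*$ is the radial Fourier multiplier $\mathfrak m_k=\int|\wh\phi_{k,(0,\w)}|^2\ud\w$, and $\mathfrak m_k\eqsim1$ on $\supp\psi_k$ by positivity. Since $x\cdot\nabla$ acts on $\Pi$ as $X_0\partial_{X_0}+X\cdot\partial_X$, each $(\xi\cdot\partial_\xi)^i\mathfrak m_k$ is uniformly bounded. So the functions $(\psi_k/\mathfrak m_k)(2^k\cdot)$ are bounded in $C_c^\infty$. We set
\[
W_k=V_k^*(\psi_k/\mathfrak m_k)(D),\qquad W=(W_k)_k .
\]
Then $V_kW_k=\psi_k(D)$ and $VW=I$.

\section{The equation on phase space}\label{sec:flow}

We now rewrite \eqref{eq:wave} as a perturbed transport equation on $Z$, and prove the flux estimate.

In Sections \ref{sec:flow}--\ref{sec:Lp} we assume that $a$ is smooth with bounded derivatives. All constants depend on $a$ only through its ellipticity and its $C^r_-$ norm. This suffices for the bounds in Theorems \ref{thm:Lp} and \ref{thm:FIO}. Indeed, mollification of $a$ gives operators that converge to $L$ in the strong resolvent sense, and $U_{-1}(t)f=-U_1(t)Lf$. So for Schwartz $f$ the corresponding $U_i(t)f$ converge in $L^2$, and our norms are lower semicontinuous under such limits.

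\subsection{The flow}

Let $q(x,\xi)=(a(x)\xi\cdot\xi)^{1/2}$, and let $\chi_t$ be the flow on $Z$ given by
\[
\dot y=q_\xi(y,\w),\qquad\dot\w=-q_x(y,\w)+(\w\cdot q_x(y,\w))\w .
\]
The pair $(y,\w/q(y,\w))$ then solves Hamilton's equations for $q$. With $\iota(y,\w)=(y,-\w)$ one has $\chi_{-t}=\iota\chi_t\iota$. For two trajectories,
\begin{equation}\label{eq:flow}
\Big|\frac{d}{dt}(z'-z)\Big|\lesssim|z'-z|,\qquad\Big|\frac d{dt}\big(\w\cdot(y'-y)\big)\Big|\lesssim d(z,z')^2 .
\end{equation}
For the second bound, note that $\w\cdot q_\xi(y',\w')=q(y',\w)+O(|\w-\w'|^2)$ by homogeneity. The derivative therefore equals $q(y',\w)-q(y,\w)-q_x(y,\w)\cdot(y'-y)+O(d^2)$, and Taylor's formula applies.

By Gronwall's lemma, $\chi_t$ is bi-Lipschitz for both distances. Its Jacobian $\mathcal J_t$ satisfies $|\partial_t\log \mathcal J_t|\lesssim1$. Hence the push-forward of densities,
\[
\F_tF=\mathcal J_{-t}\cdot(F\circ\chi_{-t}),
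\]
is a strongly continuous group on $T^p_\sigma$.

\subsection{Lifting the equation}

Below, $q$, $q_x$ and $q_\xi$ are evaluated at $z$, and $\partial_0=\partial_{X_0}$. Set $\cP_1=(q_x\cdot X)\partial_0+q_\xi\cdot\partial_X$. Let $\phi^\circ_{0,z}=\phi_{0,z}$ and $\phi^\circ_{k,z}=-\la^{-1}[(q\partial_0)^{-1}\Pi]_{k,z}$ for $k\ge1$. For a large $k_0$, chosen below, put
\[
\wt\phi_{k,z}=\phi^\circ_{k,z}+\mathbf 1_{k\ge k_0}\la^{-3/2}[(q\partial_0)^{-2}\cP_1\Pi]_{k,z}.
\]

\begin{lemma}\label{lem:approx}
With $\frac d{dt}$ denoting the derivative in $z$ along the flow,
\[
\tfrac d{dt}\wt\phi=\phi+\Op(\la^{-1}),\qquad
\tfrac d{dt}\phi=\dv(a^k\nabla\wt\phi)+\Op(1),\qquad
\nabla\wt\phi=-\tfrac\w q\phi+\Op(\la^{-1/2}).
\]
\end{lemma}

\begin{proof}
Only $k\ge k_0$ needs attention. Let $\cP=q\partial_0+\la^{-1/2}\cP_1$. Along the flow,
\[
\dot X_0=-\la q-\la^{1/2}q_x\cdot X+(\w\cdot q_x)X_0,\qquad\dot X=-\la^{1/2}q_\xi,
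\]
and $q$, $q_x$, $q_\xi$ have bounded time derivatives. So $\frac d{dt}[\Pi']=-\la[\cP\Pi']+\Op(1)$ for each profile $\Pi'$ that occurs here.

Next, $\nabla$ acts on profiles as $\la\w\partial_0+\la^{1/2}\partial_X$, which gives the third identity. Also,
\[
a^k(x)=a(y)+\la^{-1/2}X\cdot\nabla a(y)+O(\la^{-1}\lb X\rb^2),
\]
where the remainder has frequencies $O(\la^{1/2})$ in $x$. Hence $\dv(a^k\nabla[\Pi'])=\la^2[\cP^2\Pi']+\Op(\la)$. Finally, $\wt\phi=\la^{-1}[\Pi']$ for a profile with $\cP\Pi'=-\Pi+O(\la^{-1})$. This gives the first two identities.
\end{proof}

Let $\wt V=V_{\wt\phi}$ and $V^\circ=V_{\phi^\circ}$. Repeating the construction of $W$ with $i\partial_0^{-1}\Pi$ gives a right inverse $W^\circ$ of $V^\circ$, which pairs functions with a family $\Op(\la)$. Then $\wt V=V^\circ(I+W^\circ(\wt V-V^\circ))$, and $W^\circ(\wt V-V^\circ)$ is almost diagonal with constants $O(2^{-k_0/2})$. Given a sequence space on which almost diagonal operators are bounded, we fix $k_0$ so large that this operator has norm at most $\frac12$. Then
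\[
\wt W=(I+W^\circ(\wt V-V^\circ))^{-1}W^\circ
\]
satisfies $\wt V\wt W=I$.

Let $E_1$ and $E_2$ be the synthesis operators of the errors $\Op(\la^{-1})$ and $\Op(1)$ in Lemma \ref{lem:approx}. Then $\wt WE_1$ and $WE_2$ are bounded on the chosen space. Define
\begin{align*}
BF&=W\sum_k\dv\big((a-a^k)\nabla\wt V_kF_k\big),\\
(\mathbb BF)^\pm&=\tfrac12(B-WE_2)(F^+-F^-)\mp\tfrac12\wt WE_1(F^++F^-),
\end{align*}
and $\mathbb F_t=\operatorname{diag}(\F_t,\F_{-t})$. Suppose that $G=(G^+,G^-)$ solves
\begin{equation}\label{eq:lift}
\partial_tG=\mathbb F_{-t}\mathbb B\mathbb F_tG,\qquad G^\pm(0)=\tfrac12(Wu_1\pm\wt Wu_0).
\end{equation}
Put $F=\mathbb F_tG$, $u=\wt V(F^+-F^-)$ and $v=V(F^++F^-)$. By Lemma \ref{lem:approx}, $\partial_tu=v$ and $\partial_tv=-Lu$ as distributions. Our sequence spaces place $u$ and $v$ in $\bigcup_s H^{s}$, where solutions are unique. Thus
\begin{equation}\label{eq:rep}
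S(t)(u_0,u_1)=\big(\wt V(F^+-F^-),\,V(F^++F^-)\big).
\end{equation}

\subsection{A flux estimate}

\begin{proposition}\label{prop:flux}
Let $z\in Z$ and $1\le\ka\le2^j$, and let $I\subseteq[-1,1]$ be an interval. Then $F=\int_I\F_{-t}V_j^*\Phi(t)\ud t$ satisfies
\[
\big\|(\ka^{-1/2}+|z'-z|)F(z')\big\|_{L^2_{z'}}\lesssim\ka^{-1/2}\|\rho_{\ka,\chi_tz}\Phi\|_{L^2(I\times\Rn)} .
\]
\end{proposition}

\begin{proof}
The term with $\ka^{-1/2}$ is handled by the $L^2$ boundedness of $V_j^*$. Write $\chi_tz=(y(t),\w(t))$, $\xi(t)=\w(t)/q(\chi_tz)$ and $\rho=\rho_{\ka,\chi_tz}$.

\subsubsection*{An energy estimate}
Let $u,v$ be rapidly decaying in $x$, with $\partial_tu=v+f_1$ and $\partial_tv=-Lu+f_2$. Suppose that $\nabla u$, $v$, $\nabla f_1$ and $f_2$ are $O(1)$ in $L^\infty_tL^2_x$. We claim that
\begin{equation}\label{eq:ghost}
\|\rho^{-1}(\nabla u+v\xi(t))\|_{L^2(I\times\Rn)}\lesssim\ka^{-1/2}.
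\end{equation}
Let $\gamma(x)=|x|^2/\lb x\rb$, so that $|\nabla\gamma|^2\lesssim\gamma\eqsim\min(|x|^2,|x|)$, and put
\[
\Psi(t,x)=\xi(t)\cdot(x-y(t))-C_1t\,\gamma(x-y(t)).
\]
If $C_1|t|$ is small, then $|\nabla\Psi|\eqsim1$. Hamilton's equations and Taylor's formula give
\begin{align*}
\partial_t\Psi&=-1-q_x(y,\xi)\cdot(x-y)+C_1t\,q_\xi(y,\xi)\cdot\nabla\gamma-C_1\gamma,\\
q(x,\nabla\Psi)&=1+q_x(y,\xi)\cdot(x-y)-C_1t\,q_\xi(y,\xi)\cdot\nabla\gamma+O(\gamma).
\end{align*}
So $\partial_t\Psi\le-q(x,\nabla\Psi)$ for large $C_1$ and $|t|\le c/C_1$. By subdividing $I$ and translating in time, we may work on this interval.

Let $\mathcal E=|v|^2+|a^{1/2}\nabla u|^2$ and $\zeta=\nabla\Psi/q(x,\nabla\Psi)$. Integration by parts gives
\begin{align*}
\frac d{dt}\int\arctan(\ka\Psi)\,\mathcal E\ud x
&=\int\frac{\ka\,(\mathcal E\,\partial_t\Psi-2\Real\bar v\,a\nabla u\cdot\nabla\Psi)}{1+\ka^2\Psi^2}\ud x+O(1)\\
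&\le-\int\frac{\ka\,q(x,\nabla\Psi)\,|a^{1/2}(\nabla u+v\zeta)|^2}{1+\ka^2\Psi^2}\ud x+O(1).
\end{align*}
Integrate in $t$. Since $1+\ka|\Psi|\lesssim\rho$ and $|\zeta-\xi|\lesssim|x-y|\le\ka^{-1/2}\rho$, we obtain \eqref{eq:ghost}.

\subsubsection*{Application to packets}
Let $H(t,z')$ have compact support, with $\|H(t)\|_2+\|\partial_tH(t)\|_2\lesssim1$. Put
\[
u=\int H\,\wt\phi_{j,\chi_tz'}\ud z',\qquad v=v[H]=\int H\,\phi_{j,\chi_tz'}\ud z'.
\]
We have $\|a-a^j\|_\infty\lesssim2^{-j}$ and $\|\nabla(a-a^j)\|_\infty\lesssim1$. So \eqref{eq:ghost} applies, by Lemmas \ref{lem:packets} and \ref{lem:approx}. Define $y'(t)$ and $\xi'(t)$ from $z'$ in the same way as $y(t)$ and $\xi(t)$. Up to errors $O(2^{-j/2})$ in $L^2_x$,
\[
v[(\xi-\xi')H]=\nabla u+v\xi,\qquad v[(y-y')H]=(y-x)v .
\]
Therefore $\|\rho^{-1}v[\Delta_iH]\|_{L^2_{t,x}}\lesssim\ka^{-1/2}$ for each component $\Delta_i$ of $\Delta=(y-y',\xi-\xi')$.

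Now $|\Delta|\eqsim|z'-z|$ and $|\partial_t\Delta|\lesssim|\Delta|$. Given a compactly supported $h$ with $\|h\|_{L^2(Z)}=1$, we may thus take $H=h\,\mathcal J_t\,|z'-z|\,\Delta_i/|\Delta|^2$. Summation over $i$ gives
\[
\big\|\rho^{-1}v\big[h\,\mathcal J_t\,|z'-z|\big]\big\|_{L^2_{t,x}}\lesssim\ka^{-1/2},
\]
which is the dual form of the required estimate.
\end{proof}

\section{The rough term}\label{sec:rough}

In this section we split $B$ into blocks and estimate them, both at a fixed time and on average.

\subsection{Blocks}

Given levels $k$ and $j$, write $\la=2^k$, $\mu=2^j$ and $\ka=\min(\la,\mu)$.

\begin{definition}
Let $1\le M\le\ka^{1/2}$ and $\vartheta=M\ka^{-1/2}$. An \emph{$M$-block} is an operator from level $k$ to level $j$ with kernel
\[
K(z',z)=\lb m(D/\mu)(\beta e_{k,z}),\phi_{j,z'}\rb
\]
that vanishes unless $|\w-\w'|\lesssim\vartheta$. Here $\|\beta\|_\infty\le1$, $e$ is a packet family, and $m$ lies in a fixed bounded subset of $C_c^\infty$. An \emph{$M$-band} is a sum of $M$-blocks, at most one for each pair $(j,k)$, with $|j-k|\le5$.
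\end{definition}

The support condition is vacuous for $M=\ka^{1/2}$. Blocks and bands are uniformly bounded on $L^2$.

Expand $a-a^k=\sum_{l>k/2}a_l$ in the definition of $B$, and recall that $\|a_l\|_\infty\lesssim2^{-rl}$. A term with $l=\lfloor k/2\rfloor+i\le k-10$ only reaches levels with $|j-k|\le5$. It changes directions by $O(2^{i-k/2})$, and $2^{j-rl}\lesssim2^{(2-2r)i}$ because $k\ge2i$ and $r\geq 2$. Any other term reaches level $j$ only if $l\ge\max(j,k)-15$. Suppressing the sums over matrix entries and constant factors, we obtain
\begin{equation}\label{eq:decomp}
B=\sum_{M=2,4,8,\dots}M^{2-2r}T^M+\sum_{j,k\ge0}2^{j-r\max(j,k)}T_{jk},
\end{equation}
where $T^M$ is an $M$-band and $T_{jk}$ is a $\ka^{1/2}$-block.

For an interval $I\subseteq[-1,1]$, let $T_I$ denote any of the four operators $\int_I\F_{\pm t}T\F_{\pm t}\ud t$, with independent signs.

\begin{proposition}\label{prop:block}
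Let $T$ be an $M$-block and $R=2^{|j-k|}M$. For every $\eps>0$,
\begin{align}
\|T\|_{L^1\to T^1}&\lesssim R^\eps(M\la/\ka)^{\frac{n-1}2}(1+M^2\ka/\la)^{1/4},\label{eq:static}\\
\|T_I\|_{L^1\to T^1}&\lesssim|I|^{1/2}R^\eps(M\la/\ka)^{\frac{n-1}2}.\label{eq:averaged}
\end{align}
\end{proposition}

\begin{proof}
It suffices to bound the $T^1$ norm of each column of the kernel.

\subsubsection*{Localization}
For $b\ge1$, let $\Omega_b(z)$ be the set of $z'$ with $|\w'-\w|\lesssim\vartheta$ such that $\max(\rho_{\la,z}(x),\rho_{\mu,z'}(x))\le b$ for some $x$. Outside this set, $|K(z',z)|\lesssim(\la\mu)^{n/2}b^{-N}$. On it we have, for both signs,
\begin{equation}\label{eq:Omega}
\begin{gathered}
|\w'-\w|\lesssim\vartheta,\qquad|y'-y|\lesssim b\ka^{-1/2},\\
|\w'\cdot(y'-y)|\lesssim b\big(\ka^{-1}+\la^{-1/2}|\w'\pm\w|\big).
\end{gathered}
\end{equation}
Moving $z'$ by $O(\mu^{-1/2})$ in the metric $d$ changes $\rho_{\mu,z'}$ by a bounded factor. So \eqref{eq:Omega} persists on neighborhoods of that size, and
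\begin{equation}\label{eq:vol}
|\Omega_b(z)^*|\lesssim b^nM^{n-1}\ka^{-n}(1+M^2\ka/\la)^{1/2}.
\end{equation}
Summing \eqref{eq:CS} over dyadic multiples of $b$, we find that the part of $K(\cdot,z)$ outside $\Omega_b(z)$ has $T^1$ norm $O(R^nb^{-N})$. We fix $b=R^{\eps/n}$, so that this is $O(1)$.

\subsubsection*{The fixed-time bound}
Let $\Phi_z=m(D/\mu)(\beta e_{k,z})$. Then
\begin{equation}\label{eq:size}
\|\rho_{\ka,z}\Phi_z\|_2\lesssim\la^{\frac{n-1}2}\ka^{1/2}.
\end{equation}
Indeed, $\rho_{\ka,z}|\Phi_z|$ is dominated by the convolution of $\mu^n\lb\mu x\rb^{-N}$ with $\rho_{\la,z}|e_{k,z}|$. If $\mu\ge\la$, use $L^1*L^2\subseteq L^2$. If $\mu<\la$, use $L^2*L^1$ in the direction of $\w$ and $L^1*L^2$ in the other directions. Now \eqref{eq:CS}, \eqref{eq:vol} and \eqref{eq:size} give \eqref{eq:static}.

\subsubsection*{The averaged bound}
After reversing time if necessary, the column of $T_I$ at $z$ is $F=\int_I\F_{-t}V_j^*\Phi_{\chi_{\pm t}z}\ud t$. Put $z_0=z$ for the sign $+$ and $z_0=\iota z$ for the sign $-$. Then $\rho_{\ka,\chi_{\pm t}z}=\rho_{\ka,\chi_tz_0}$, so Proposition \ref{prop:flux} and \eqref{eq:size} yield
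\begin{equation}\label{eq:fluxused}
\big\|(\ka^{-1/2}+|z'-z_0|)F\big\|_2\lesssim|I|^{1/2}\la^{\frac{n-1}2}.
\end{equation}
Outside $\Omega=\bigcup_{t\in I}\chi_{-t}\Omega_b(\chi_{\pm t}z)$, the function $F$ has $T^1$ norm $O(|I|)$. For dyadic $\nu$, let $\Omega^\nu$ be the part of $\Omega$ where $\ka^{-1/2}+|z'-z_0|\eqsim\nu$. We claim that
\begin{equation}\label{eq:vol2}
|(\Omega^\nu)^*|\lesssim b^n\nu^2(M/\ka)^{n-1}.
\end{equation}

Let $z'\in(\Omega^\nu)^*$, and write $(y,\w)=\chi_tz_0$ and $(y',\w')=\chi_tz'$. By \eqref{eq:Omega}, at some time $t\in I$,
\begin{equation}\label{eq:meet}
|\w'\mp\w|\lesssim\vartheta,\qquad|y'-y|\lesssim b\ka^{-1/2},\qquad|\w'\cdot(y'-y)|\lesssim b\nu\ka^{-1/2}.
\end{equation}
In particular $d(z',z_0)^2\lesssim b\nu^2$. For the sign $+$ we have $\nu\lesssim b\vartheta$. For the sign $-$ we have $\nu\lesssim b$, and either $\vartheta\gtrsim1$ or $\nu\gtrsim1$. So only $O(\log(2bM))$ values of $\nu$ occur.

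By \eqref{eq:flow}, the bounds \eqref{eq:meet} persist for a time $\ka^{-1/2}/\nu$. For the bound on $\w'+\w$, use that $\vartheta\gtrsim1$ or $\nu\gtrsim1$. Hence \eqref{eq:meet} holds at one of $O(\nu\ka^{1/2})$ fixed times. At each of these it defines a set of $z'$ of measure $O(b^n\vartheta^{n-1}\nu\ka^{-n/2})$. This proves \eqref{eq:vol2}. Now apply \eqref{eq:CS} and \eqref{eq:fluxused} on each $\Omega^\nu$, and sum over $\nu$.
\end{proof}

We pass from blocks to bands with a logarithmic loss, in the spirit of \cite{Se}.

\begin{corollary}\label{cor:block}
Let $1\le p\le2$ and $\eps>0$. There is an $\alpha\in(\frac12,1)$ such that every $M$-block satisfies
\begin{align*}
\|T\|_{T^p\to T^p}&\lesssim R^\eps(M\la/\ka)^{2s(p)}(1+M^2\ka/\la)^{1/4},\\
\|T_I\|_{T^p\to T^p}&\lesssim|I|^\alpha R^\eps(M\la/\ka)^{2s(p)} .
\end{align*}
For an $M$-band, these norms are $O(M^{2s(p)+1/2+\eps})$ and $O(|I|^\alpha M^{2s(p)+\eps})$.
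\end{corollary}

\begin{proof}
First let $T$ be a band and $p=1$. By the localization step above, its kernels satisfy
\begin{equation}\label{eq:bandkernel}
|K(z',z)|\lesssim2^{kn}\big(1+2^{k/2}d(z,z')/M\big)^{-N}.
\end{equation}
Let $F$ be an atom on a ball of radius $\varrho$. It has $O(\log 2M)$ levels with $2^{k/2}\varrho\le M^2$. Each has $L^1$ norm at most $1$, and we apply Proposition \ref{prop:block} to each.

Let $F'$ consist of the other levels. Then $\F_tF'$ is a bounded multiple of an atom on a ball of radius $\eqsim\varrho$. On the double of that ball, $T\F_tF'$ is again a bounded multiple of an atom. Outside it, \eqref{eq:bandkernel} bounds the $T^1$ norm by
\[
\sum_{2^{k/2}\varrho>M^2}M^{2n}(2^{k/2}\varrho/M)^{-N}\lesssim1 .
\]
So $T$ and $T_I$ have norms $O(M^{n/2+\eps})$ and $O(|I|^{1/2}M^{(n-1)/2+\eps})$ on $T^1$.

For blocks and bands alike, we also have $\|T_I\|\lesssim|I|\,\|T\|$. A weighted geometric mean of the two bounds raises the exponent of $|I|$ above $\frac12$, at the cost of a small power of $M$. Interpolation with $L^2$ finishes the proof.
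\end{proof}

\subsection{Elliptic estimates}

\begin{lemma}\label{lem:elliptic}
Consider one of the following two cases:
\begin{enumerate}
\item $Y^s=\HT^{s,p}_{FIO}$, with $1\le p\le2$, $s(p)<r-1$ and $s_0<s<r$;
\item $Y^s=B^s_{p,\infty}(\Rn)$, with $1\le p\le\infty$ and $|s|<r$.
\end{enumerate}
Then $L:Y^{s+1}\to Y^{s-1}$. There are an operator $P\in OPS^{-2}_{1,1/2}$ and an $\eps>0$, locally uniform in $s$, such that
\[
PL-I:Y^{s+1-\eps}\to Y^{s+1},\qquad LP-I:Y^{s-1}\to Y^{s-1+\eps}.
\]
In particular, $\|u\|_{Y^{s+1}}\eqsim\|Lu\|_{Y^{s-1}}+\|u\|_{Y^{s-1}}$.
\end{lemma}

\begin{proof}
Write $L=L^\sharp-\dv(A^\flat\nabla)$ with $A^\flat=\sum_k(a-a^k)\psi_k(D)$. Then $L^\sharp\in OPS^2_{1,1/2}$ is elliptic, and we let $P$ be a parametrix for it. Operators in $OPS^m_{1,1/2}$ map $Y^{s+m}$ to $Y^s$ for all $s$; in case (1) see \cite[Theorem 6.10]{HPR}. So it suffices to show that $A^\flat:Y^{s-\eps}\to Y^s$.

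Decompose $A^\flat$ as in \eqref{eq:decomp}, now without the factor $2^j$. In case (2) the claim follows from the bound $\|\psi_j(D)\beta\psi_k(D)\|_{L^p\to L^p}\lesssim\|\beta\|_\infty$.

In case (1) we use $\psi_k(D)=V_kW_k$ and Corollary \ref{cor:block}. A term with $2^l\eqsim M2^{k/2}$ and $l\le k-10$ has norm $O(2^{-rk/2}M^{2s(p)+1/2-r+\eps})=O(2^{-k/2})$, since $M\le2^{k/2}$. The other terms have norm on $Y^s$ at most $2^{(j-k)s-r\max(j,k)}$ times
\[
(\la\mu)^{s(p)}\ \text{ if }2j\le k,\qquad(\la\mu)^\eps(\la^2/\ka)^{s(p)}(\ka^2/\la)^{1/4}\ \text{ if }2j\ge k .
\]
The first of these bounds comes from \eqref{eq:emb}. For $\eps=0$ the resulting exponent of $2$ is continuous in $(j,k)$, and linear between the rays $j=0$, $2j=k$, $j=k$ and $k=0$. It is negative on these rays, because $s>s(p)-r$, $s>3s(p)-2r$, $s(p)+\frac14<r$ and $s<r$, respectively. So the series converges with a gain. The last statement of the lemma follows by interpolating the $Y^{s+1-\eps}$ norm.
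\end{proof}

\section{Regularity on Hardy spaces for Fourier integral operators}\label{sec:FIO}

This section contains the proof of Theorem \ref{thm:FIO}. We need the following version of Young's estimate \cite{Yo}.

\begin{lemma}\label{lem:young}
Let $(A(t))_{|t|\le1}$ be a strongly continuous family of bounded operators on a Banach space. Suppose that $\|\int_IA(t)\ud t\|\le C_0|I|^\alpha$ for all intervals $I$, where $\frac12<\alpha<1$. Then the propagator of $\partial_tG=A(t)G$ is bounded in terms of $C_0$ and $\alpha$ alone.
\end{lemma}

\begin{proof}
Let $Y_I$ be the propagator across $I$. Put $R_I=Y_I-1-\int_IA$ and $\Gamma(h)=\sup_{|I|\le h}|I|^{-2\alpha}\|R_I\|$. Since $\sup_t\|A(t)\|<\infty$, we have $\Gamma(h)\to0$ as $h\to0$. If $I_1$ and $I_2$ are the halves of $I$, then $R_I=R_{I_1}+R_{I_2}+(Y_{I_2}-1)(Y_{I_1}-1)$. Hence
\[
\Gamma(2h)\le2^{1-2\alpha}\Gamma(h)+(C_0+h^\alpha\Gamma(h))^2 .
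\]
Let $\Gamma_0=(C_0+1)^2/(1-2^{1-2\alpha})$ and $h_0=\Gamma_0^{-1/\alpha}$. For $h\le h_0$, the bound $\Gamma(h)\le\Gamma_0$ implies $\Gamma(2h)\le\Gamma_0$. So $\Gamma(h_0)\le\Gamma_0$, and it remains to compose $O(1/h_0)$ propagators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FIO}]
The entries of $S(t)$ are symmetric, and $(\HT^{s,p}_{FIO})^*=\HT^{-s,p'}_{FIO}$ for $p<\infty$ \cite[Proposition 6.8]{HPR}. So a bound on $\bH^{s,p}_{FIO}$ gives one on $\bH^{1-s,p'}_{FIO}$, and for the boundedness we may assume that $p\le2$. Write $X^s=\bH^{s,p}_{FIO}$ and $\A(u,v)=(v,-Lu)$.

\subsubsection*{The interval $s(p)\le s<r$}
Let $\sigma=s-1$. By \eqref{eq:decomp} and Corollary \ref{cor:block}, the norm of $B_I$ on $T^p_\sigma$ is at most a multiple of $|I|^\alpha$ times
\[
\sum_MM^{2-2r+2s(p)+\eps}+\sum_{j,k}2^{j+(j-k)\sigma-(r-\eps)\max(j,k)}(\la^2/\ka)^{s(p)} .
\]
The first sum converges for small $\eps$, since $s(p)<r-1$. In the second sum the exponent is linear between the rays $k=0$, $j=k$ and $j=0$. For small $\eps$ it is negative on them, since $\sigma<r-1$, $s(p)<r-1$ and $\sigma\ge s(p)-1>2s(p)-r$.

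As $a$ is smooth, \eqref{eq:decomp} also holds with $r$ arbitrarily large. So $B$ itself is bounded on $T^p_\sigma$, although not uniformly in $a$. Lemma \ref{lem:young} therefore applies to \eqref{eq:lift}, and gives a uniform bound. By \eqref{eq:rep} and Lemma \ref{lem:packets}, $S(t)$ is bounded on $X^s$ for $|t|\le1$. The group law covers the other times.

\subsubsection*{The full interval}
For $s(p)\le s<r$, Lemma \ref{lem:elliptic} gives $\|\mathbf u\|_{X^{s+1}}\eqsim\|\A\mathbf u\|_{X^s}+\|\mathbf u\|_{X^s}$. Since $\A$ commutes with $S(t)$, the bound passes to $X^{s+1}$. Because $s(p)+1<r$, it now holds on $[s(p),r+1)$.

To go down, let $s_0<s\le s(p)$ and write
\[
(u_0,u_1)=\A(-Pu_1,u_0)+(0,u_1-LPu_1).
\]
By Lemma \ref{lem:elliptic}, this decomposes $X^s$ boundedly into $\A X^{s+1}+X^{s+\eps}$. So bounds on $X^{s+1}$ and $X^{s+\eps}$ imply the bound on $X^s$. As $\eps$ is locally uniform, we reach every $s>s_0$.

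\subsubsection*{Well-posedness}
Now let $a\in C^r_-$ be general, $p<\infty$ and $s,s-1\in J_p$. By Lemma \ref{lem:elliptic} and duality, $\A:X^s\to X^{s-1}$. For Schwartz data $\mathbf f$, the function $S(t)\mathbf f$ is locally bounded in $X^{s'}$ for some $s'>s$, and it solves $\partial_t\mathbf u=\A\mathbf u$ weakly. So it is locally Lipschitz in $X^{s-1}$, and continuous in $X^s$ by interpolation.

By density, $S(t)$ is a strongly continuous group on $X^s$ and on $X^{s-1}$. For $\mathbf f\in X^s$ it satisfies $\partial_tS(t)\mathbf f=\A S(t)\mathbf f=S(t)\A\mathbf f$ in $X^{s-1}$. Duhamel's formula now gives a solution in the stated class. If $\mathbf u$ is the difference of two solutions, then $\tau\mapsto S(t-\tau)\mathbf u(\tau)$ has derivative zero in $X^{s-1}$, so $\mathbf u=0$.
\end{proof}

\section{Regularity on $L^p$}\label{sec:Lp}

We turn to Theorem \ref{thm:Lp}. From Section \ref{sec:rough} we need only \eqref{eq:decomp}, \eqref{eq:bandkernel} and case (2) of Lemma \ref{lem:elliptic}.

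\subsection{Waves issuing from a ball}

\begin{proposition}\label{prop:ball}
Let $0<\delta\le1$, and let $(u_0,u_1)\in H^1\times L^2$ be supported in a ball of radius $O(\delta)$. Then for $|t|\lesssim1$ the solution with these data satisfies
\[
\|\partial_tu(t)\|_{L^1}\lesssim\mathcal N:=\delta^{1/2}(\|\nabla u_0\|_2+\|u_1\|_2)+\delta^{-1/2}\|u_1\|_{H^{-1}} .
\]
\end{proposition}

\begin{proof}
Take the ball centered at $0$, and let $\Lambda=\{0\}\times S^{n-1}$. For $|\tau|\lesssim1$ put
\[
w_\tau(k,z)=\delta^{1/2}+2^{-k/2}+\min(1,d(z,\chi_\tau\Lambda)),\qquad\|F\|_{\mathcal T_\tau}=\|w_\tau^{3/2}F\|_2 .
\]

\subsubsection*{Operators}
Clearly $\F_t:\mathcal T_\tau\to\mathcal T_{\tau+t}$. If $|j-k|\lesssim1$, then
\[
w_\tau(j,z')\lesssim(1+2^{k/2}d(z,z'))\,w_\tau(k,z).
\]
So almost diagonal operators are bounded on $\mathcal T_\tau$ by Schur's test, uniformly in $\delta$ and $\tau$.

The operator $B$ is also uniformly bounded. Since $2^{-k/2}\le w_\tau(k,z)\le3$, the second sum in \eqref{eq:decomp} has norm at most a multiple of $\sum_{j,k}2^{j-2\max(j,k)+3k/4}<\infty$. For a block of $T^M$, partition $Z$ into cells comparable to balls of radius $M^{5/4}2^{-k/2}$. Between neighboring cells $w_\tau^{3/2}$ varies by a factor $O(M^{15/8})$, and we use the $L^2$ bound. The remaining pairs of cells contribute $O(1)$, by \eqref{eq:bandkernel} and Schur's test. Thus $T^M$ has norm $O(M^{15/8})$, which is summable against $M^{2-2r}\le M^{-2}$.

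\subsubsection*{The data}
We have $w_0^2\lesssim\delta+2^{-k}+|\w\cdot y|+|y|^2$. Insert
\[
\w\cdot y=\w\cdot x-\w\cdot(x-y),\qquad|y|^2=|x|^2-2x\cdot(x-y)+|x-y|^2
\]
into the pairing with a packet family $e$. This gives
\[
\|w_0^2V_e^*f\|_{T^2_\sigma}\lesssim\delta\|f\|_{H^\sigma}+\|xf\|_{H^\sigma}+\||x|^2f\|_{H^\sigma}+\|f\|_{H^{\sigma-1}} .
\]
Apply this to $u_1$ with $\sigma=0$, and to $u_0$ with $\sigma=1$, using Poincar\'e's inequality. The right side is $O(\delta^{1/2}\mathcal N)$. Since $w_0\ge\delta^{1/2}$, the data in \eqref{eq:lift} satisfy $\|G^\pm(0)\|_{\mathcal T_0}\lesssim\delta^{1/4}\mathcal N$.

\subsubsection*{The $L^1$ norm}
We claim that, for each ball $\mathcal B\subseteq\Rn$ of radius $O(1)$,
\begin{equation}\label{eq:L1}
\|VF\|_{L^1(\mathcal B)}\lesssim\delta^{-1/4}\|F\|_{\mathcal T_\tau}.
\end{equation}
It suffices to prove that $\|VF\|_{L^1(\mathcal B)}\lesssim\varrho\|F\|_2$ when $w_\tau\eqsim\varrho$ on $\supp F$, and to sum over dyadic $\varrho\gtrsim\delta^{1/2}$. For $\varrho\gtrsim1$ this is Cauchy--Schwarz.

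For small $\varrho$, the support of $F$ is covered by $O(\varrho^{1-n})$ balls of radius $\varrho$, because $\chi_\tau$ is bi-Lipschitz. Split $F$ into disjointly supported pieces $F^i$, one for each ball. Let $(y_i,\w_i)$ be the centers, and put
\[
Q_i(x)=\big(1+\varrho^{-2}|x-y_i|^2+\varrho^{-4}(\w_i\cdot(x-y_i))^2\big)^n .
\]
On the support of $F^i$ we have $2^{-k/2}\lesssim\varrho$, so there the products $Q_i\phi_{k,z}$ form a packet family. Hence
\[
\|VF^i\|_1\le\|Q_i^{-1}\|_2\|Q_iVF^i\|_2\lesssim\varrho^{\frac{n+1}2}\|F^i\|_2 .
\]
Cauchy--Schwarz in $i$ proves the claim.

\subsubsection*{Conclusion}
Iteration of \eqref{eq:lift} expresses $F(t)=\mathbb F_tG(t)$ as a series. Its $i$-th term is the integral, over a simplex of volume $|t|^i/i!$, of
\[
\mathbb F_{t-t_1}\mathbb B\,\mathbb F_{t_1-t_2}\cdots\mathbb B\,\mathbb F_{t_i}G(0).
\]
Multiplying out the matrices gives $2^{i+1}$ terms. Each has norm at most $C^{i+1}\delta^{1/4}\mathcal N$ in some $\mathcal T_\tau$ with $|\tau|\le|t|$, where $\tau$ depends on the times and the signs. Apply \eqref{eq:L1} to each term, and use \eqref{eq:rep}. By finite propagation speed, $\partial_tu(t)$ is supported in a ball of radius $O(1)$, so the proof is complete.
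\end{proof}

\subsection{Sobolev spaces}

A \emph{dyadic system} is a sequence $(\eta_k)_{k\ge0}$ of even Schwartz functions on $\R$ with $\eta_k=\eta(2^{-k}\cdot)$ for $k\ge1$, where $\eta$ vanishes at $0$ to order at least $r+10$. We use two standard consequences of the Gaussian heat kernel bounds for $L$ (see \cite{DOS}). The operators $\eta_k(\sqrt L)$ are bounded on $L^p$, $1\le p\le\infty$, uniformly in $k$ and in terms of finitely many Schwartz seminorms. Also, $\|(1+4^{-k}L)^{-n}\|_{L^1\to L^2}\lesssim2^{kn/2}$.

\begin{lemma}\label{lem:orth}
For dyadic systems $(\eta_k)$ and $(\eta'_j)$, $1\le p\le\infty$ and $0<\gamma<r+1$, the product of $\eta_k(\sqrt L)$ and $\eta'_j(|D|)$, in either order, has norm $O(2^{-\gamma|j-k|})$ on $L^p$.
\end{lemma}

\begin{proof}
By duality it suffices to show that $\eta_k(\sqrt L):L^p\to B^\sigma_{p,\infty}$ has norm $O(2^{k\sigma})$ for $|\sigma|<r+1$. This holds for $\sigma=0$, and the set of such $\sigma$ is convex. For $k\geq 1$ one has $L\eta_k(\sqrt L)=4^k(\tau^2\eta)_k(\sqrt L)$. So if $|\sigma+1|<r$, Lemma \ref{lem:elliptic} lets us pass from $\sigma$ to $\sigma+2$ by using $\tau^2\eta$, and from $\sigma+2$ to $\sigma$ by using $\tau^{-2}\eta$. For $k=0$ only upward steps are needed. Finitely many steps cover $|\sigma|<r+1$.
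\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
Let $i\in\{-1,0,1\}$ and $|\sigma|,|\sigma-i|<r+1$. By interpolation and duality, \eqref{eq:Lp} follows if $U_i(t):\HT^{\sigma-i+2s(p),p}\to\HT^{\sigma,p}$ for $p=1$ and $p=2$. For $p=2$, Lemma \ref{lem:orth} and Schur's test give $\|f\|_{H^\sigma}\eqsim\|(1+L)^{\sigma/2}f\|_2$, and the spectral theorem applies.

For $p=1$, choose an even $\eta_0$ with $\wh\eta_0\in C_c^\infty$ and no zeros in $[-2,2]$. Put $\eta=\tau^{2m}\eta_0$ for a large integer $m$. Define two more systems by $\eta^*=(\tau^{-2}+\tau^2)\eta$, $\eta_0^*=(1+\tau^2)\eta_0$ and $\wt\eta_k=\psi_k/\eta_k$.

Let $f\in L^2$ be supported in a ball of radius $O(\delta)$, and put $\delta_k=\max(\delta,2^{-k})$. By finite propagation speed, $\eta_k(\sqrt L)f$ and $L^{-1}\eta_k(\sqrt L)f$ are supported in a ball of radius $O(\delta_k)$ for $k\ge1$. Apply Proposition \ref{prop:ball} to the data $(\eta_k(\sqrt L)f,0)$, $(0,\eta_k(\sqrt L)f)$ and $(L^{-1}\eta_k(\sqrt L)f,0)$. This gives
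\begin{equation}\label{eq:piece}
\|U_i(t)\eta_k(\sqrt L)f\|_1\lesssim2^{-ik}\delta_k^{1/2}\|\eta_k^*(\sqrt L)f\|_2
\end{equation}
for $i=-1,0,1$, respectively. For $k=0$, \eqref{eq:piece} follows from Cauchy--Schwarz. Since $\sum_k\wt\eta_k\eta_k=1$, Lemma \ref{lem:orth} yields
\begin{equation}\label{eq:sum}
\|U_i(t)f\|_{B^\sigma_{1,1}}\lesssim\sum_k2^{k(\sigma-i)}\delta_k^{1/2}\|\eta_k^*(\sqrt L)f\|_2 .
\end{equation}

Let $\mathfrak a$ be an atom of the local Hardy space \cite{Go}. That is, $\mathfrak a$ is supported in a ball of radius $\delta\le1$, $\|\mathfrak a\|_2\le\delta^{-n/2}$, and $\int\mathfrak a=0$ if $\delta<1$. Then $g_j=\eta_j(|D|)\mathfrak a$ is supported in a ball of radius $O(\delta_j)$, and
\begin{equation}\label{eq:atom}
\|g_j\|_2\lesssim\min\big(\delta^{-n/2},2^{jn/2}2^j\delta\big),\qquad\sum_j2^{-j\frac{n-1}2}\delta_j^{1/2}\|g_j\|_2\lesssim1 .
\end{equation}
Put $f_j=\eta_j(|D|)g_j$. Lemma \ref{lem:orth}, on $L^2$ and on $L^1$, shows that
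\[
\|\eta_k^*(\sqrt L)f_j\|_2\lesssim2^{-\gamma|j-k|}\min(1,2^k\delta_j)^{n/2}\|g_j\|_2 .
\]
Take $\gamma>|\sigma-i|$. Then \eqref{eq:sum}, with $\delta_j$ in place of $\delta$, gives
\[
\|U_i(t)f_j\|_{B^\sigma_{1,1}}\lesssim2^{j(\sigma-i)}\delta_j^{1/2}\|g_j\|_2,
\]
and the same holds for all translates of $f_j$. With $s'=\sigma-i+\frac{n-1}2$ we can write $\lb D\rb^{-s'}\mathfrak a=\sum_j2^{-js'}\Theta_j*f_j$, where $\|\Theta_j\|_1\lesssim1$. By \eqref{eq:atom}, $U_i(t)\lb D\rb^{-s'}\mathfrak a$ is uniformly bounded in $B^\sigma_{1,1}\subseteq\HT^{\sigma,1}$. This proves \eqref{eq:Lp}.

For the last statement, Lemma \ref{lem:orth} with $\gamma=2$ shows that \eqref{eq:atom} also holds with $\eta_j^*(\sqrt L)\mathfrak a$ in place of $g_j$. If $\Real\zeta=\frac{n-1}4$, then $(1+L)^{-\zeta}\wt\eta_k(\sqrt L)$ has norm $O(\lb\zeta\rb^C2^{-k(n-1)/2})$ on $L^1$. By \eqref{eq:piece}, $(1+L)^{-\zeta}U_0(t):\HT^{0,1}\to L^1$ has norm $O(\lb\zeta\rb^C)$. Analytic interpolation with $L^2$, and duality, complete the proof.
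\end{proof}

\section{Counterexamples}\label{sec:counter}

It remains to prove Theorem \ref{thm:sharp}.

\subsection{Reductions}

It suffices to construct a sequence of examples whose operator norms tend to infinity, with $a-I$ small in $L^\infty$ and bounded in $C^r_-$. Indeed, we may take the test functions to have compact support. By finite propagation speed, each example then depends only on the coefficients in a ball. We cut off the perturbations $a-I$ outside these balls, translate them far apart, and add them.

The next lemma reduces matters to a derivative with respect to the coefficients. Write $\|f\|_{(m)}=\|\lb D/\la\rb^mf\|_2$. Suppose that $a$ is uniformly elliptic with $|\partial^\gamma a|\lesssim_\gamma\la^{|\gamma|}$. Commuting the energy estimate with $(1+\la^{-2}L)^{m/2}$, and using rescaled elliptic regularity, we get
\begin{equation}\label{eq:energy}
\|\nabla_{t,x}u(t)\|_{(m)}\lesssim_m\|\nabla_{t,x}u(0)\|_{(m)}+\int_0^t\|(\partial_t^2+L)u\|_{(m)} .
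\end{equation}

\begin{lemma}\label{lem:linear}
For $\zeta\in[0,1]^\ell$, let $a^{(\zeta)}=a^{(0)}+\sum_i\zeta_i\beta_iI$ be uniformly elliptic, with $|\partial^\gamma a^{(\zeta)}|\lesssim_\gamma\la^{|\gamma|}$. Suppose that $\|f\|_{(m)}\lesssim_m1$ for all $m$ and that $\|g\|_2\lesssim1$. Put $\Xi(\zeta)=\lb\cos(t_*\sqrt{L_\zeta})f,g\rb$.

Let $I_i$ be an interval containing all times at which a causal curve from $\{0\}\times\supp f$ to $\{t_*\}\times\supp g$ can meet $\supp\beta_i$. If $|\partial^\gamma\beta_i|\lesssim_\gamma\la^{|\gamma|-1}|I_i|^{-1}$, then for every $\eps>0$,
\[
|\partial_{\zeta_1}\cdots\partial_{\zeta_\ell}\Xi(0)|\lesssim_\eps\sup|\Xi|^{1-\eps}.
\]
\end{lemma}

\begin{proof}
Let $u_\zeta$ be the solution with data $(0,f)$, so that $\Xi=\lb\partial_tu_\zeta(t_*),g\rb$. A $\zeta$-derivative of $u_\zeta$ solves the wave equation with zero data and with sources $\dv(\beta_i\nabla v)$, where $v$ is a derivative of lower order. By causality we may multiply these sources by $\mathbf 1_{I_i}(t)$ without changing the pairing with $g$. Induction with \eqref{eq:energy} then shows that every derivative of $\Xi$ is $O(1)$. Now use the interpolation inequality $\|\Xi\|_{C^\ell}\lesssim\|\Xi\|_\infty^{1-\ell/m}\|\Xi\|_{C^m}^{\ell/m}$ with $m$ large.
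\end{proof}

\subsection{The ranges of $p$ and $s$}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
By duality we may let $p\le2$. In view of the diagonal entries of $S(1)$, two statements suffice:
\begin{itemize}
\item $\cos\sqrt L$ can be unbounded on $\HT^{\sigma,p}_{FIO}$ if $s(p)>r-1$, $\sigma>r+1$ or $\sigma+1<s_0$;
\item $\cos\sqrt L$ can be unbounded from $\HT^{\sigma+2s(p),p}$ to $\HT^{\sigma,p}$ if $|\sigma|>r+1$.
\end{itemize}
We use Lemma \ref{lem:linear} with $\ell=1$, $t_*=1$, $I_1=[0,1]$ and $a^{(0)}=I$, after normalizing $f$ and $g$ in $L^2$. The function $\beta$ will have size $O(\la^{-r})$ and frequencies $O(\la)$. It suffices that $|\Xi'(0)|$ exceed the product of the relevant norms of $f$ and $g$ by a power of $\la$. Duhamel's formula gives
\[
\Xi'(0)=c\iint k(\xi,\eta)\wh\beta(\xi-\eta)\wh f(\eta)\overline{\wh g(\xi)}\ud\xi\ud\eta,\qquad
k(\xi,\eta)=\frac{\cos|\xi|-\cos|\eta|}{|\xi|^2-|\eta|^2}\,\xi\cdot\eta .
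\]
Fix $h\neq0$ with $0\le\wh h\in C_c^\infty(B(0,\frac1{100}))$, and let $h_1=e^{ix_1}h$.

\subsubsection*{Scattering into all directions}
Let $\la\in\frac\pi2+2\pi\mathbb N$. In a fixed fine lattice, choose $N_0\eqsim\la^{(n-1)/2}$ points $\xi^\nu$ that are $\la^{1/2}$-separated, with $||\xi^\nu|-\la|\le\frac1{100}$ and $\xi^\nu_1,\xi^\nu_2\ge\la/2$. By the Salem--Zygmund bound for random trigonometric polynomials, there are signs such that $v=N_0^{-1/2}\sum_\nu\pm e^{i\xi^\nu\cdot x}$ satisfies $\|v\|_\infty\lesssim\log\la$. Put
\[
g=vh,\qquad f=e^{i\eta^0\cdot x}h,\qquad\beta=\la^{-r}(\log\la)^{-1}\Real(e^{-i\eta^0\cdot x}v).
\]
Each packet interacts with $O(1)$ of the $\xi^\nu$, so the packet coefficients of $g$ are $O(\lb y\rb^{-N})$. Hence $g$ has norm $O(\la^{-\sigma}\log\la)$ in both $\HT^{-\sigma,p'}_{FIO}$ and $\HT^{-\sigma,p'}$. In the two cases below the conjugate half of $\beta$ does not contribute, since $\xi_2^\nu\ge\la/2$.

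For $\eta^0=\la e_1$ we have $-k\eqsim\la$ on the domain of integration, so $|\Xi'(0)|\eqsim\la^{1-r}/\log\la$. Since $\|f\|_{\HT^{\sigma,p}_{FIO}}\lesssim\la^{\sigma-s(p)}$, by \eqref{eq:norms} below, this settles the case $s(p)>r-1$. For $\eta^0=e_1$ we have $-k\eqsim\la^{-1}$, so $|\Xi'(0)|\eqsim\la^{-1-r}/\log\la$. This settles both cases with $\sigma>r+1$.

\subsubsection*{Scattering to lower frequencies}
Let $\mu\in\{1,\la^{1/2}\}$ and $g_0=h_1(\mu\,\cdot)$. Put $f=e^{i\la x_1}g_0$, $g=\cos(|D|)g_0$ and $\beta=\la^{-r}\cos(\la x_1)$. The packet coefficients of $f$ are $O(\la^{(n-1)/4}\lb\mu y\rb^{-N})$, and they vanish unless $|\w-e_1|\lesssim\la^{-1/2}$. Those of $g_0$ are $O(\mu^{-(n-1)/4}\rho_{\mu,z}(0)^{-N})$. As $\cos|D|$ preserves the spaces,
\begin{equation}\label{eq:norms}
\|f\|_{\HT^{\sigma,p}_{FIO}}\lesssim\la^{\sigma-s(p)}\mu^{-n/p},\qquad\|g\|_{\HT^{-\sigma,p'}_{FIO}}\lesssim\mu^{-\sigma-s(p)-n/p'} .
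\end{equation}
Add the values of $\Xi'(0)$ for $\la$ and $\la+\pi$, with the same $\mu$. The terms with $\cos|\eta|$ cancel to leading order, and the other terms have one sign. So $|\Xi'(0)|\gtrsim\la^{-r-1}\mu^{1-n}$ for one of the two. Dividing by the norms leaves $\la^{-r}(\mu/\la)^{\sigma+1}(\la\mu)^{s(p)}$. If $\sigma+1<s_0$, this is a positive power of $\la$ for one of the two values of $\mu$.

\subsubsection*{Sources on a line}
Write $\eta=(\eta_1,\eta')$, and let $\wh f(\eta)=\la^{-(n-1)/2}\wh h(\eta_1-\la,\eta'/\la)$. Then $\|f\|_{\HT^{\sigma+2s(p),p}}\eqsim\la^\sigma$. By stationary phase in $\eta'$, the function $v=e^{i|D|}f$ is $O(1)$. Take $\beta=\la^{-r}\Real(e^{-ix_1}v)$ and $g=h_1$. In $\Xi'(0)$, the part $\frac12e^{i|\eta|}$ of $\cos|\eta|$ contributes $\gtrsim\la^{-r-1}$, since its phase almost cancels that of $\wh\beta$. The other two terms are smaller by a factor $\la^{-(n-1)/2}$, again by stationary phase. This settles the case $\sigma<-r-1$.
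\end{proof}

\subsection{Coefficients below $C^{1,1}$}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
Fix $r\in(1,2)$ and a number $\ell$ of layers. Let $\eps=c\ell^{-2}$ for a small constant $c>0$. For large $K$, put
\[
\mu=K^{2/(2-r)},\qquad\theta=K/\mu\le K^{-1},\qquad\la=K^\ell\mu^{2n+6}.
\]
Then $\theta^2\mu^r=1$. Implicit constants may depend on $r$ and $\ell$, but not on $K$. Write $x=(x_1,x_2,x'')$, where $x''$ is absent if $n=2$.

\subsubsection*{The lenses}
Fix $0\le\eta\in C_c^\infty(0,1)$ with integral $1$. Fix a smooth $1$-periodic $Q\ge0$ with $Q(Y)=Y^2$ for $|Y|\le\frac13$. In the variables $T=Kx_1$ and $Y=\mu x_2$, let
\[
\mathfrak n=1+\eps\theta^2\sum_{i=1}^\ell\eta(T-iK)Q(Y),\qquad a^{(0)}=\operatorname{diag}(\mathfrak n^{-1},\mathfrak n^{-1},1,\dots,1).
\]
Then $\|a^{(0)}-I\|_{C^r}\le C\eps$ with $C$ absolute. A ray in the $(x_1,x_2)$-plane has covector $(E,\theta P)$, where $E^2+\theta^2P^2=\mathfrak n$, and it satisfies
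\[
\frac{dY}{dT}=\frac PE,\qquad\frac{dP}{dT}=\frac\eps{2E}\sum_i\eta(T-iK)Q'(Y).
\]
We follow the rays from the origin with $|P(0)|<\eps$. On them $|P|\le\frac1{200}$, and $E=1+O(\theta^2)$ with all derivatives. Put $Y_i=Y(iK)$. A ray has \emph{itinerary} $\mathbf j=(j_1,\dots,j_i)\in\Z^i$ if $|Y_l-j_l|<\frac14$ for all $l\le i$. There are $O(K^i)$ itineraries of length $i$.

We claim that the rays with a given itinerary are parametrized by $Y_i$ in an interval, and that for $iK-2\le T\le(i+1)K$,
\begin{equation}\label{eq:expand}
\partial Y/\partial Y_i\eqsim\lb T-iK\rb,\qquad|\partial^mY/\partial Y_i^m|\lesssim_m\lb T-iK\rb\quad(m\geq 2).
\end{equation}
Suppose inductively that all derivatives of $P(iK)$ with respect to $Y_i$ are $O(1/K)$. This holds for $i=1$. Inside the $i$-th layer the rays solve an $O(\theta^2)$ perturbation of $Y''=\eps\eta(T-iK)(Y-j_i)$. So $\partial Y/\partial Y_i\eqsim1$ there, $\partial(P/E)/\partial Y_i\eqsim1$ at the exit, and higher derivatives are bounded. Between the layers the rays are straight, which gives \eqref{eq:expand}. It follows that all derivatives of $Y_i$ with respect to $Y_{i+1}$ are $O(1/K)$. This closes the induction.

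For each itinerary, the length of the ray is thus a smooth function $\varphi_{\mathbf j}(x_1,x_2)$ on part of the slab $i-2/K\le x_1\le i+1$, with gradient $(E,\theta P)$. Define
\[
\Phi_{\mathbf j}=(\varphi_{\mathbf j}^2+|x''|^2)^{1/2},\qquad
A_{\mathbf j}^2=\frac{K\,\mathfrak n\,\varphi_{\mathbf j}}{\Phi_{\mathbf j}^{n-1}\,E\,E(0)\,\partial Y/\partial P(0)} .
\]
These solve the eikonal equation and the transport equation $\dv(A^2a^{(0)}\nabla\Phi)=0$ in $\Rn$. They continue $\Phi=|x|$ and $A=|x|^{-(n-1)/2}$ along the geodesics. For $|x''|\lesssim\theta$ we have $\Phi_{\mathbf j}=x_1+O(\theta^2)$, and \eqref{eq:expand} gives
\[
A_{\mathbf j}^2\eqsim K^{1-i}\lb T-iK\rb^{-1},\qquad|\partial^\gamma A_{\mathbf j}|\lesssim\mu^{|\gamma|}A_{\mathbf j},\qquad|\partial^\gamma\nabla\Phi_{\mathbf j}|\lesssim\mu^{|\gamma|}.
\]

\subsubsection*{Selecting the rays}
We discard the rays that have no itinerary by differentiating with respect to weak perturbations in front of the lenses. Let $0\le\chi\in C_c^\infty(-\frac1{10},\frac1{10})$ equal $1$ on $[-\frac1{20},\frac1{20}]$. Put
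\[
m_i=K\eta(T-iK+2)\sum_{j\in\Z}\chi(Y-j),\qquad\beta_i=-2\la^{-1}m_i,
\]
with an extra factor $\chi(|(x_2,x'')|/(\eps\theta))$ in $m_1$. Let $f=\la^{n/2}f_0(\la x)\chi(K|x|)$, where $f_0\ne0$ is radial and $\wh f_0\in C_c^\infty(\Rn\setminus\{0\})$. The function $g$ will be supported where $|x_1-t_*|\le\frac1{10K}$.

All propagation speeds are at most $1$. So the causal curves in Lemma \ref{lem:linear} stay in $|x_1-t|\le\frac1{10K}$, and the lemma applies with $I_i=[i-\frac5{2K},i-\frac1{2K}]$. As these intervals are disjoint, the sources can only act in the order $1,\dots,\ell$. Hence $\partial_{\zeta_1}\cdots\partial_{\zeta_\ell}\Xi(0)=\lb\partial_tv_\ell(t_*),g\rb$. Here $v_0$ is the solution for $a^{(0)}$ with data $(0,f)$, and $v_i$ solves
\[
(\partial_t^2+L_0)v_i=\mathbf 1_{I_i}(t)\dv(\beta_i\nabla v_{i-1})
\]
with zero data.

\subsubsection*{Geometric optics}
For $t\in I_1$, $v_0$ is a flat wave. By stationary phase in the angular variables, it equals $w_0=\la^{-1/2}|x|^{-(n-1)/2}G(\la(t-|x|))$, cut off near $x=0$, up to $O(\la^{-1})$ in the norms of \eqref{eq:energy}. Here $G\neq0$ is a fixed Schwartz function.

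Let $b_l(x)$ be the integral of $m_l$ along the geodesic up to $x$, and put $B_{\mathbf j}=A_{\mathbf j}b_1\cdots b_i$. Then $|\partial^\gamma b_l|\lesssim\mu^{|\gamma|}$, and $b_l$ vanishes unless $|Y_l-j_l|\le\frac18$. So $B_{\mathbf j}$ extends smoothly by zero to $x_1\le i+1$. Set
\[
w_i=(-1)^i\la^{-1/2}\sum_{\mathbf j\in\Z^i}B_{\mathbf j}\,G^{(i)}(\la(t-\Phi_{\mathbf j})),
\]
cut off smoothly in $i+1-\frac1{4K}<x_1<i+1$. We use $w_i$ for $t\le i+1-\frac1{2K}$. For such $t$, this cutoff and the factor $\mathbf 1_{I_i}$ cause errors $O(\la^{-N})$, and $w_i$ is $O(\la^{-N})$ before $I_i$.

By the eikonal and transport equations, the leading terms of $(\partial_t^2+L_0)w_i$ and $\dv(\beta_i\nabla w_{i-1})$ agree. What remains is a sum of $O(K^i)$ terms. Each has size $O(\la^{-1/2}K^{-i/2}\mu^3)$ and decays rapidly off a set of measure $O(\la^{-1})$, and each derivative costs at most $\la$. Induction with \eqref{eq:energy} gives
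\begin{equation}\label{eq:WKB}
\|\nabla_{t,x}(v_i-w_i)(t)\|_{(m)}\lesssim_m\la^{-1}K^{i/2}\mu^3\le\mu^{-2n-3}.
\end{equation}

\subsubsection*{The lower bound}
Let $\mathcal D$ be the set where $\frac14\le x_1-\ell\le\frac12$, $|t-x_1|\le\frac1{10K}$ and $|(x_2,x'')|\le1$. Write $\partial_tw_\ell=\sum_{\mathbf j}h_{\mathbf j}$. Behind the support of $m_l$ we have $b_l\gtrsim1$ if $|Y_l-j_l|\le\frac1{50}$ and the initial angle is at most $\eps\theta/50$. By \eqref{eq:expand}, each such interval of $Y_l$ is mapped onto an interval of $Y_{l+1}$ of length $\gtrsim K$. So for $\gtrsim K^\ell$ itineraries, $B_{\mathbf j}\gtrsim K^{-\ell/2}$ on a set of $x$ of measure $\gtrsim\theta^{n-1}$. Thus
\begin{equation}\label{eq:main}
\sum_{\mathbf j}\iint_{\mathcal D}|h_{\mathbf j}|\gtrsim\la^{-1/2}K^{\ell/2}\theta^{n-1}\ge\mu^{-2n-2}.
\end{equation}

We bound the overlaps as in C\'ordoba's argument \cite{Co}. Suppose that $\mathbf j$ and $\mathbf j'$ differ for the last time at the index $l$. For given $\mathbf j$ there are $O(K^l)$ such $\mathbf j'$. The two rays through a common point satisfy $|Y_l-Y_l'|\ge\frac12$, and the backward flow from one layer to the previous one is $O(K)$-Lipschitz. Hence $|\partial_{x_2}(\varphi_{\mathbf j}-\varphi_{\mathbf j'})|\gtrsim\theta K^{l-\ell-1}$ on the common domain, which is an interval for fixed $x_1$. Moreover,
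\[
\min(|h_{\mathbf j}|,|h_{\mathbf j'}|)\lesssim\la^{1/2}K^{-\ell/2}\lb\la(t-\Phi_{\mathbf j})\rb^{-2}\lb\la(\varphi_{\mathbf j}-\varphi_{\mathbf j'})\rb^{-2}
\]
on $\mathcal D$. Integrating first in $t$ and then in $x_2$, we obtain
\[
\sum_{\mathbf j\ne\mathbf j'}\iint_{\mathcal D}\min(|h_{\mathbf j}|,|h_{\mathbf j'}|)\lesssim\la^{-1/2}K^{\ell/2}\theta^{n-1}\cdot\frac{K^{\ell+1}}{\la\theta^2}.
\]
The last factor tends to $0$ as $K\to\infty$. Now
\[
\Big|\sum_{\mathbf j} h_{\mathbf j}\Big|\ge\sum_{\mathbf j}|h_{\mathbf j}|-\sum_{\mathbf j\ne\mathbf j'}\min(|h_{\mathbf j}|,|h_{\mathbf j'}|).
\]
So \eqref{eq:WKB} and \eqref{eq:main} give $\iint_{\mathcal D}|\partial_tv_\ell|\gtrsim\mu^{-2n-2}$.

\subsubsection*{Conclusion}
Choose $t_*\in[\ell,\ell+1]$ such that the same lower bound holds on the slice of $\mathcal D$ at time $t_*$. Let $g$ be the complex sign of $\partial_tv_\ell(t_*)$ on this slice, and zero elsewhere. By Lemma \ref{lem:linear} there is a $\zeta$ with
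\[
\|\cos(t_*\sqrt{L_\zeta})f\|_p\gtrsim|\Xi(\zeta)|\gtrsim\mu^{-4n-4}\ge\la^{-C_r/\ell}\qquad(1\le p\le2),
\]
where $C_r$ does not depend on $\ell$. On the other hand, $\|f\|_{\HT^{\alpha,p}}\lesssim\la^{\alpha-n(1/p-1/2)}$.

Rescale $x$ by $t_*$, so that the time becomes $1$. The $C^r$ norm of the perturbation is then at most $C\eps(\ell+1)^2+o(1)\le\frac12$. Finally, choose $r_\nu\uparrow2$, then $\ell_\nu\geq\nu C_{r_\nu}$, and then $K_\nu$ sufficiently large. Gluing these examples gives a single $a\in\bigcap_{r<2}C^r_-$ with the required property.
\end{proof}

\end{document}
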